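# Almost zero-dimensional Polish groups and the homeomorphism groups of Menger continua

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every almost zero-dimensional Polish group is zero-dimensional, or homeomorphic to complete Erdős space $\mathfrak E_c$, or homeomorphic to $\mathfrak E_c^\omega$. In particular, the homeomorphism groups of the Sierpiński carpet and of the universal Menger continua are homeomorphic to $\mathfrak E_c^\omega$. The starting point is the theorem of Dijkstra and Lipham that closed $\sigma$C-sets in almost zero-dimensional spaces are C-sets. We use it to put ordinal ranks on cohesive sets, and these ranks control a back-and-forth construction.

## 1. Introduction

All spaces are separable and metrizable. A *C-set* is an intersection of clopen sets. A space is *almost zero-dimensional* (AZD) if every point has a neighbourhood basis of C-sets. It is *cohesive* if every point has a neighbourhood containing no nonempty clopen set. The basic example is complete Erdős space
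$$\mathfrak E_c=\{x\in\ell^2: x_i\in\{0\}\cup\{1/n:n\ge1\}\text{ for all }i\}.$$

### Previous results

Let $M$ be a universal Menger continuum $\mu^n$ with $n\ge1$, or an $n$-dimensional Sierpiński carpet $M^{n+1}_n$ with $n\ge 1$, $n\ne3$. Let $\mathcal H(M)$ be its homeomorphism group, with the compact-open topology. The study of the topology of these groups goes back to Brechner [2].

* Oversteegen and Tymchatyn [11] proved that $\mathcal H(M)$ is AZD, and hence at most one-dimensional.
* Dijkstra [3] proved that $\mathcal H(M)$ is not zero-dimensional by embedding $\mathfrak E_c$ in it. This replaced an inadequate argument in [2].
* Dijkstra, van Mill and Steprāns [8], answering questions from [10], proved that $\mathfrak E_c$ does not contain arbitrarily small closed sets that are one-dimensional at every point. Consequently neither $\mathfrak E_c^\omega$ nor $\mathcal H(M)$ is homeomorphic to $\mathfrak E_c$; see [8, 3].
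* Dijkstra [4] characterized $\mathfrak E_c^\omega$ and proved that it absorbs every nonempty Polish AZD factor.

This leaves $\mathfrak E_c^\omega$ as the natural candidate for $\mathcal H(M)$. To my knowledge, the topological type of $\mathcal H(M)$ has remained open, even for the Menger curve and the planar carpet.

For AZD Polish groups in general, classifications were known for special families. Nondiscrete, weakly closed, line-free subgroups of separable reflexive Banach spaces are homeomorphic to $\mathfrak E_c$ (Dobrowolski, Grabowski and Kawamura [9]). Polishable $F_\sigma$ ideals, with their Polish topologies, are zero-dimensional or homeomorphic to $\mathfrak E_c$ (Dijkstra and van Mill [6]).

### New results

Fix a compatible left-invariant metric $\lambda$ on a Polish group $G$. For $\delta>0$, call $A\subset G$ *$\delta$-cohesive* if every nonempty relatively clopen subset of $A$ has $\lambda$-diameter greater than $\delta$. Call $G$ *rich* if every neighbourhood of $1$ contains a nonempty set that is $\delta$-cohesive for some $\delta>0$.

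**Theorem A.** *Let $G$ be an almost zero-dimensional Polish group that is not zero-dimensional. If $G$ is rich, then $G$ is homeomorphic to $\mathfrak E_c^\omega$. Otherwise $G$ is homeomorphic to $\mathfrak E_c$.*

The zero-dimensional case is classical. So the complete list of topological types of uncountable AZD Polish groups is
$$2^\omega,\qquad \omega\times2^\omega,\qquad \omega^\omega,\qquad \mathfrak E_c,\qquad \mathfrak E_c^\omega .$$

**Corollary B.** *The groups $\mathcal H(\mu^n)$ for $n\ge1$, and $\mathcal H(M_n^{n+1})$ for $n\geq 1$, $n\neq3$, are all homeomorphic to $\mathfrak E_c^\omega$.*

*Proof.* By the results quoted above, these Polish groups are AZD, not zero-dimensional, and not homeomorphic to $\mathfrak E_c$. ∎

**Corollary C.** *Every analytic P-ideal on $\omega$ containing the finite sets is, in its Polish group topology, zero-dimensional or homeomorphic to $\mathfrak E_c$ or to $\mathfrak E_c^\omega$.*

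*Proof.* By Solecki [12], the Polish topology is given by a metric $\varphi(A\triangle B)$, where $\varphi$ is a lower semicontinuous submeasure. Its closed balls are closed in the coarser zero-dimensional topology inherited from $2^\omega$. So the group is AZD. ∎

Section 2 derives the rank lemma from the Dijkstra–Lipham theorem. Section 3 treats groups that are not rich. Section 4 gives a criterion for two AZD spaces to be homeomorphic, and Sections 5 and 6 verify it for rich groups. We do not use the characterization in [4].

## 2. C-sets and ranks

Subspaces of AZD spaces are AZD. By the Lindelöf property, every C-set is a countable intersection of clopen sets, and every open subset of an AZD space is a countable union of C-sets.

**Theorem 2.1** (Dijkstra–Lipham [5, §4]). *Two disjoint C-sets can be separated by a clopen set. In an AZD space, every closed set that is a countable union of C-sets is a C-set.*

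The following consequence can also be obtained from [7, Corollary 4.20].

**Lemma 2.2.** *Let $F$ be a C-set in an AZD space $X$. Every relatively clopen $D\subset F$ has the form $F\cap C$ with $C$ clopen in $X$.*

*Proof.* Both $D$ and $F\setminus D$ are closed in $X$ and are countable unions of C-sets. Apply both parts of Theorem 2.1. ∎

Throughout, $G$ is an AZD Polish group. Put
$$|g|=\lambda(1,g),\qquad d(x,y)=|xy^{-1}|,\qquad \rho=\max(\lambda,d).$$
The metric $d$ is right-invariant, and $\rho$ is complete [1, §1.2]. Let $B[r]=\{g:|g|\le r\}$, and let $O(p,r)$ be the open $\rho$-ball of radius $r$ about $p$. We have
$$\lambda(xt,yt)\le\lambda(x,y)+2|t|,\qquad d(gx,gy)\le d(x,y)+2|g|. \tag{1}$$

Say that $\tau>0$ is *$\varepsilon$-small at $p$* if $|h|$, $|p^{-1}hp|$ and $|php^{-1}|$ are all less than $\varepsilon/3$ whenever $h\in B[\tau]$. In that case the triangle inequality gives
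$$B[\tau]\;O(p,\varepsilon/3)\;B[\tau]\subset O(p,\varepsilon). \tag{2}$$
By continuity of the group operations, for each $x$ and $\varepsilon$ some $\tau$ is $\varepsilon$-small at every point of a neighbourhood of $x$.

Unions, left translates and relatively clopen subsets of $\delta$-cohesive sets are $\delta$-cohesive. By (1), the right translate of a $\delta$-cohesive set by $t$ is $(\delta-2|t|)$-cohesive when $2|t|<\delta$. Also:

$$\text{a subgroup that is not zero-dimensional is $\delta$-cohesive for some $\delta>0$.} \tag{3}$$

Indeed, otherwise left translates of its small clopen subsets would form a base for it.

**Lemma 2.3 (rank lemma).** *Let $A\subset G$ be $\delta$-cohesive, let $V$ be a C-set in $G$ of $\lambda$-diameter at most $\delta$, and let $\eta>0$. There is an ordinal-valued function $\alpha$ on $A$ such that:*

1. *$\alpha^{-1}(0)=A\setminus V$;*
2. *every other fibre of $\alpha$ has $\rho$-diameter at most $\eta$;*
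3. *every set $A_\beta=\{a\in A:\alpha(a)\le\beta\}$ is $\delta$-cohesive.*

*Proof.* The set $A\setminus V$ is a union of clopen subsets of $A$, so it is $\delta$-cohesive. Give its points rank $0$. Unions of $\delta$-cohesive sets are $\delta$-cohesive. So, by transfinite recursion, it suffices to show the following: if $T$ is $\delta$-cohesive and $A\setminus V\subset T\subsetneq A$, then there is $P\subset A$ of $\rho$-diameter at most $\eta$ such that $P\not\subset T$ and $T\cup P$ is $\delta$-cohesive.

Work in the AZD space $A$. Choose C-sets $F_m$, $m<\omega$, of diameter at most $\eta$ whose interiors cover $A$. Let $P_m$ be the smallest C-set containing $T\cap F_m$. Then $P_m\subset F_m$.

Suppose that $P_m\subset T$ for every $m$. Then $T\cap F_m=P_m$ for every $m$, so $T$ is closed and is a countable union of C-sets. By Theorem 2.1, $T$ is a C-set. Hence $A\setminus T\subset V$ contains a nonempty clopen subset of $A$. This contradicts the $\delta$-cohesion of $A$.

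So some $P=P_m$ is not contained in $T$. By Lemma 2.2 and the minimality of $P$, every nonempty clopen subset of $P$ meets $T$. Thus every nonempty clopen subset of $T\cup P$ meets $T$, and therefore has $\lambda$-diameter greater than $\delta$. ∎

## 3. Groups that are not rich

A *witness topology* on a space $X$ is a coarser zero-dimensional separable metrizable topology $\mathcal W$ such that every point of $X$ has a neighbourhood basis of $\mathcal W$-closed sets.

**Theorem 3.1** (Dijkstra–van Mill [6, §3]). *A nonempty cohesive space is homeomorphic to $\mathfrak E_c$ if it has a witness topology $\mathcal W$ such that every point has a neighbourhood that is completely metrizable in $\mathcal W$.*

**Proposition 3.2.** *If $G$ is neither zero-dimensional nor rich, then $G$ is homeomorphic to $\mathfrak E_c$.*

*Proof.* By (3), $G$ is cohesive. Choose a C-set neighbourhood $U$ of $1$ such that $U\cup U^{-1}$ contains no nonempty $\delta$-cohesive set for any $\delta$. Every nonempty $A\subset U$ has a nonempty clopen subset $A'$ of arbitrarily small $\lambda$-diameter. Applying the same fact to $(A')^{-1}$ shows that $A$ has nonempty clopen subsets of arbitrarily small $\rho$-diameter.

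Remove such subsets one at a time. For each $n$ this gives a decreasing transfinite sequence $(F^n_\xi)$ from $U$ to $\varnothing$, with intersections taken at limits, such that
$$P^n_\xi=F^n_\xi\setminus F^n_{\xi+1}$$
is nonempty, is clopen in $F^n_\xi$, and has $\rho$-diameter at most $2^{-n}$. By Lemma 2.2 and induction, all the $F^n_\xi$ are C-sets in $G$. Each sequence is countable, being a strictly decreasing sequence of closed sets. We build the $(n+1)$st sequence by exhausting $P^n_0$, then $P^n_1$, and so on. It then contains every term of the $n$th sequence.

Fix a countable dense subgroup $\Lambda$ of $G$ and a countable family of C-sets containing a neighbourhood basis at every point. There is a countable Boolean algebra of clopen sets, invariant under left translation by $\Lambda$, that generates a topology $\mathcal W$ in which these C-sets and all the $F^n_\xi$ are closed. Then $\mathcal W$ is a witness topology. The interiors of the sets $gU$, $g\in\Lambda$, cover $G$. So it suffices to prove that $(U,\mathcal W)$ is completely metrizable.

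Take closures in a metrizable compactification $L$ of $(U,\mathcal W)$, and put
$$T^n_\xi=\overline{F^n_\xi}\setminus\overline{F^n_{\xi+1}},\qquad H_n=\bigcup_\xi T^n_\xi .$$
Then $P^n_\xi\subset T^n_\xi\subset\overline{P^n_\xi}$, so $U\subset H_n$. The set $L\setminus H_n$ is the union, over countably many limit ordinals $\zeta$, of the sets $\big(\bigcap_{\xi<\zeta}\overline{F^n_\xi}\big)\setminus\overline{F^n_\zeta}$. Hence $H_n$ is a $G_\delta$ in $L$.

Let $z\in\bigcap_nH_n$, and let $\xi_n$ be the unique ordinal with $z\in T^n_{\xi_n}$. Because the sequences refine one another, the sets $P^n_{\xi_n}$ decrease. They are nonempty and closed in $G$, so they shrink to a point $x\in U$. Every $\mathcal W$-neighbourhood of $x$ contains almost all of them, so $z=x$. Thus $U=\bigcap_nH_n$ is a $G_\delta$ in $L$, and Theorem 3.1 applies. ∎

## 4. A homeomorphism criterion

We describe a way of moving through a space in which convergence is recorded by countably many running totals.

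A *ledger* on a space $X$ consists of a starting position and a tree of finite sequences of *rounds*, called *histories*. Round $r\ge1$ carries a finite nonempty sequence of *positions* in $X$, a *bill* $c_r\in[0,\infty)^r$, and possibly other data. The most recent position of a history is its *current position*.

A *play* is an infinite branch of the tree. It *converges* if the sequence of all its positions converges. We put $c_r(i)=0$ for $i>r$, and
$$c(N,n)=\sum_{r>N}\ \sum_{i\le n}c_r(i).$$

We require that every history of length $r-1$, with current position $x$, can be extended in each of the following ways.

* **(M1)** For every $x'\in X$ there is a next round whose only position is $x'$.
* **(M2)** Let $c\in[0,\infty)^r$, let $C\ni x$ be clopen, let $F$ be finite, and let $E_1,\dots,E_r$ be C-sets. Then there is a next round with bill $c$ whose positions lie in $C$ and whose last position is not in $F$. Moreover, each $E_m$ that contains the last position contains all positions of this round.

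We also require three conditions on plays.

* **(L1)** If $c(0,n)<\infty$ for every $n$, then the play converges.
* **(L2)** Let a play $\mathcal P$ converge to $x$. For every $n$ and $\eta>0$ there is a neighbourhood $U$ of $x$ such that, for all large $N$, every play that shares its first $N$ rounds with $\mathcal P$ and has all later positions in $U$ satisfies $c(N,n)<\eta$.
* **(L3)** Let $\mathcal P$ converge to $x$. For every neighbourhood $U$ of $x$ there are $n$ and $\eta>0$ such that, for all large $N$, every play that shares its first $N$ rounds with $\mathcal P$ and satisfies $c(N,n)<\eta$ has all later positions in $U$.

Applying (L2) to $\mathcal P$ itself gives the converse of (L1). So whether a play converges depends only on its bills.

**Lemma 4.1.** *Let $C$ be nonempty and clopen, and let $E_1,\dots,E_r$ be C-sets. There is a finite partition of $C$ into clopen pieces, each containing a base point that belongs to every $E_m$ meeting the piece.*

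*Proof.* Use induction on the number of sets $E_m$ that meet $C$. If some point of $C$ lies in all of them, one piece suffices. Otherwise $C$ is covered by clopen sets, each of which misses one of them. Pass to a countable subcover, make it disjoint, and group its members according to a set $E_m$ that they miss. This partitions $C$ into finitely many clopen sets, each meeting fewer of the $E_m$. ∎

**Theorem 4.2.** *Any two AZD spaces that admit ledgers are homeomorphic.*

*Proof.* Call the spaces $X$ and $Y$. Fix sequences $(E_m)_{m\ge1}$ and $(E'_m)_{m\ge1}$ of C-sets in $X$ and $Y$ that contain neighbourhood bases at all points.

We build a finitely branching tree. A node of height $r$ carries clopen *cells* $C\subset X$ and $D\subset Y$. It also carries histories of length $r$ in $X$ and in $Y$ that have the same bills and whose current positions lie in $C$ and $D$. The cells at the root are $X$ and $Y$. We arrange the following.

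* **(a)** On each side, the cells of the children of a node partition its cell, and the positions in their last rounds lie in its cell.
* **(b)** If $m\le r$ and the $X$-cell of a node of height $r$ meets $E_m$, then all positions in round $r$ of its $X$-history lie in $E_m$. The same holds for $Y$ and $E'_m$.

Consider a node of height $r-1$. Partition $C$ and $D$ by Lemma 4.1, using the first $r$ C-sets on each side. For each base point $e\in C$, extend the $X$-history to $e$ by (M1). Then extend the $Y$-history inside $D$ by (M2), with the same bill and with the sets $E'_1,\dots,E'_r$. Call its last position the *response* to $e$. Symmetrically, each base point in $D$ receives a response in $C$. Using the finite sets in (M2), we make the responses distinct from each other and from all base points.

Give the responses pairwise disjoint clopen neighbourhoods inside $C$ or $D$ that contain no base points. Choose each neighbourhood to miss those of the first $r$ C-sets that do not contain the response. Delete these neighbourhoods from the pieces of the two partitions. Each base point now defines a child, whose cells are the remainder of its piece and the neighbourhood of its response. Conditions (a) and (b) hold.

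A point $x\in X$ determines a unique branch whose $X$-cells contain it. By (b), the $X$-play along this branch converges to $x$. The $Y$-play has the same bills, so it converges to some point $h(x)$. By (a), $h(x)$ lies in every $Y$-cell of the branch, so it determines the same branch. Hence the symmetric construction gives an inverse of $h$.

To prove continuity at $x$, let $U'$ be a closed neighbourhood of $h(x)$. Obtain $n$ and $\eta$ from (L3) in $Y$, and then $U$ from (L2) in $X$. Choose a neighbourhood $E_m\subset U$ of $x$ and a large $N\ge m$. Let $C$ be the cell of $x$ at height $N$.

If $x'\in C\cap E_m$, then the plays of $x'$ share their first $N$ rounds with those of $x$. By (b), all later $X$-positions lie in $E_m\subset U$. So $c(N,n)<\eta$, and all later $Y$-positions lie in $U'$. Hence $h(x')\in U'$. Thus $h$ is continuous, and by symmetry so is $h^{-1}$. ∎

## 5. Construction of a ledger on a rich group

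In Sections 5 and 6, $G$ is rich.

Informally, we follow the position by one ball at each depth $n$. When a ball is created, the position is confined to a much smaller cohesive set, called a cage. Leaving the cage costs a definite amount. After that, the position is confined to sublevel sets of a rank function from Lemma 2.3. Unless further costs are incurred, each exit from a ball of depth $n+1$ then lowers the rank. This is why finite bills force convergence.

### 5.1. Scales

Put $\sigma_0=1$. Given $\sigma_j$, use richness and a left translation to choose $\delta_j>0$ and a $4\delta_j$-cohesive set $K_j$ with
$$1\in K_j\subset B[\sigma_j/2].$$
Then $4\delta_j<\sigma_j$. Choose a C-set $V_j$ and $0<\varepsilon_j\le\delta_j/10$ with
$$B[3\varepsilon_j]\subset V_j\subset B[\delta_j/2],$$
and put $\sigma_{j+1}=\varepsilon_j/100$. All three numerical sequences decrease to $0$, and $\varepsilon_j\le8^{-j-1}$. Let
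$$S_j=\bigcup_{m\ge j}K_jK_{j+1}\cdots K_m .$$
Then $1\in S_j=K_jS_{j+1}\subset B[\sigma_j]$.

A *$(\delta,j)$-set* is a set of the form $AS_j$, where $At$ is $\delta$-cohesive for every $t\in S_j$. The following facts are immediate from Section 2.

* A $(\delta,j)$-set is $\delta$-cohesive.
* A $(\delta,j)$-set is a $(\delta',j')$-set whenever $\delta'\le\delta$ and $j'\ge j$, because $AS_j=(AK_j)S_{j+1}$.
* If $Q$ is a $(\delta,j)$-set, then so is $B[R]Q$.
* Each $aS_j=(aK_j)S_{j+1}$ is a $(\delta_j,j+1)$-set.
* The group $G$, being a union of left translates of $K_0$, is a $(\delta_0,0)$-set.

### 5.2. Cycles and constraints

Rounds consist of *steps*, each of which produces one position. Between steps we keep the following data.

**Cycles.** There is one current *cycle* $\gamma_n$ at each *depth* $n\ge0$, and $\gamma_{n+1}$ is a *child* of $\gamma_n$. The children of a cycle are numbered $m=1,2,\dots$ in order of birth. Each cycle $\gamma$ has an *index* $j(\gamma)$, a *weight* $w(\gamma)$ and a *budget* $b(\gamma)$. It also has a counter $\operatorname{pay}(\gamma)$, initially $0$.

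The root $\gamma_0$ never ends. It has index $0$, weight $1$ and budget $1$. If $\gamma$ is born at position $p$ as the $m$th child of $\gamma^-$, then:

* its *ball* is $O(p,\varepsilon)$, where $\varepsilon=\varepsilon_{j(\gamma^-)}$;
* $j(\gamma)$ is the least $j>j(\gamma^-)$ such that $3\sigma_j$ is $\varepsilon$-small at $p$;
* $w(\gamma)=4^{-m}\min\{w(\gamma^-),\sigma_{j(\gamma)}\}$;
* $b(\gamma)=b(\gamma^-)/8$ if $\gamma^-$ is the root or the cage of $\gamma^-$ (defined below) is still present, and $b(\gamma)=2^{-m}b(\gamma^-)/8$ otherwise.

At depth $n\geq 1$, both the radius of the ball and the budget are at most $8^{-n}$.

**Constraints.** For each $n\ge1$ there is a *slot* $n$, which is empty or holds one *constraint*. A constraint has a fixed *core* $Z\subset G$. It also has a *margin* $R$ and a *damage*, both initially $0$. Its *region* is $B[R]Z$. A constraint in slot $n$ is either a *cage*, owned by $\gamma_n$, or a *route*, owned by $\gamma_{n+1}$.

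Let $Q_n$ be the intersection of the regions in the slots $\le n$, with $Q_n=G$ if there are none. We maintain two invariants.

* **(I1)** The current position lies in all current balls and all regions. The regions decrease as the slot number increases.
* **(I2)** The region in slot $n$, if there is one, is a $(\delta_{j(\gamma_n)},j(\gamma_{n+1}))$-set.

They imply that $Q_n$ is a $(\delta_{j(\gamma_n)},j(\gamma_{n+1}))$-set for every $n\ge0$.

### 5.3. Restarts

A *restart at depth $l\ge1$*, at position $p$, consists of the following operations.

1. End the current cycles of depth $\ge l$, and empty the slots $\ge l$.
2. If $l\ge2$, slot $l-1$ holds a cage, and $\operatorname{pay}(\gamma_{l-1})\ge b(\gamma_{l-1})$, remove that cage. We say that it is *released*.
3. Let a new $\gamma_l$ be born at $p$. If $l\ge2$ and slot $l-1$ does not hold a cage, put a new route there, replacing the old route if there is one.
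4. Put a cage for $\gamma_l$ in slot $l$. Then, successively for $n>l$, let a new $\gamma_n$ be born at $p$ and put a cage for it in slot $n$.

The initial state is obtained by a restart at depth $1$ at the position $1\in G$.

**Making a cage in slot $n$.** Let $j=j(\gamma_n)$. The set $Q_{n-1}$ is a union of left translates of $S_j$. Choose $a$ with $p\in aS_j\subset Q_{n-1}$, and take $aS_j$ as the core.

**Making a route in slot $n$.** Let $j^-<j<j^+$ be the indices of $\gamma_{n-1},\gamma_n,\gamma_{n+1}$, and let $q$ be the centre of the ball of $\gamma_n$. A route carries a *plan* $(A,\alpha,g)$, obtained as follows.

* If slot $n$ is empty, start a fresh plan. Write $Q_{n-1}=AS_{j+1}$ with $A$ being $\delta_{j^-}$-cohesive. Obtain $\alpha$ from Lemma 2.3 with $V=qV_{j^-}$ and $\eta=\varepsilon_j/10$. Put $g=1$, and write $p=gas$ with $a\in A$ and $s\in S_{j+1}$.
* If slot $n$ holds an old route with plan $(A,\alpha,g_0)$ and margin $R$, keep $A$ and $\alpha$. The old core has the form $g_0A_{\beta_0}u_0S_{j_0}$ given in (4) below, and $p$ lies in the old region. So we can write $p=hg_0as$ with $|h|\le R$, $a\in A_{\beta_0}$ and $s\in u_0S_{j_0}\subset S_{j+1}$. Put $g=hg_0$.

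In both cases $p=gas$. Factor $s=ut$ with $u\in K_{j+1}\cdots K_{j^+-1}$ and $t\in S_{j^+}$, taking $u=1$ if $j^+=j+1$. The new route has *rank* $\beta=\alpha(a)$ and core
$$Z=gA_\beta\,u\,S_{j^+}. \tag{4}$$

This core contains $p$. It is a $(\delta_j,j^+)$-set, because $uS_{j^+}\subset S_{j+1}$ and $\delta_{j^-}-2\sigma_{j+1}\ge\delta_j$. We check after the definition of steps that it lies in $Q_{n-1}$.

### 5.4. Steps and rounds

Every step ends in the same way. If the new position lies outside some current ball, let $l$ be the least depth at which this happens. We say that the step *exits* $\gamma_l$, and we restart at depth $l$.

**A free round $r$** consists of one step, from the current position $x$ to an arbitrary $x'\in G$. For the constraint in slot $n$, with core $Z$, margin $R$ and owner of weight $w$, put
$$s_n=\max\{0,\ d(x',Z)-R\}+2^{-r}w ,$$
and add $s_n/w$ to its damage. Remove every constraint whose damage now exceeds $1$. We say that these constraints are *killed*. To the margin of the survivor in slot $n$, add the sum of the $s_m$ over all survivors in slots $m\ge n$. This sum is finite, as Lemma 6.1 shows. Now $x'$ lies in every surviving region.

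For $n\le r$, the bill $c_r(n)$ is the damage just added in slot $n$ (zero if the slot was empty), plus an extra $1$ if $\rho(x,x')>2^{-n}$.

**A paid step** in round $r$ has a *level* $i\le r$ and an *amount* in $[0,b(\gamma_r)]$. Add the amount to $\operatorname{pay}(\gamma_n)$ for $i\le n\le r$. If $O(p,\varepsilon)$ is the ball of $\gamma_r$, move to a point
$$x'\in Q_{r-1}\quad\text{with}\quad \varepsilon\le\rho(p,x')<2\varepsilon. \tag{5}$$
This causes a restart at some depth $\le r$.

For every clopen $C'$ containing the current position, infinitely many points of $C'$ satisfy (5). Indeed, let $j=j(\gamma_{r-1})$, so that $\varepsilon=\varepsilon_j$ and $Q_{r-1}$ is $\delta_j$-cohesive. Suppose that $\rho(p,\cdot)$ omitted a value $\theta\in[\varepsilon,2\varepsilon)$ on $C'\cap Q_{r-1}$. Then $C'\cap Q_{r-1}\cap O(p,\theta)$ would be a nonempty clopen subset of $Q_{r-1}$ of diameter at most $4\varepsilon_j<\delta_j$, which is impossible.

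**A paid round $r$** has a prescribed bill $c\in[0,\infty)^r$. For $i=1,\dots,r$ in turn, make paid steps of level $i$, at least one, until their amounts add up to $c(i)$. Each amount is the minimum of the current $b(\gamma_r)$ and the unpaid part of $c(i)$. Lemma 6.4 shows that this process terminates.

**The invariants are preserved.** Only the nesting of the regions remains to be checked. A constraint is created only when all deeper slots are empty. Each increase in its margin is also added to the margins of all surviving shallower constraints. Since $B[R]B[R']\subset B[R+R']$, nesting persists once it holds at creation.

Nesting holds at creation for cages and for routes with fresh plans. Suppose a plan in slot $n$ is continued. By induction, $g_0AS_{j+1}$ lay in all shallower regions when the old route was created. Since then no shallower constraint has been created, and each surviving shallower margin has grown by at least $R\ge|h|$. Hence $Z\subset hg_0AS_{j+1}\subset Q_{n-1}$.

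The histories of our ledger are all finite sequences of free and paid rounds, together with all choices made in them.

## 6. Verification

**Lemma 6.1.** *A constraint owned by $\gamma$ has margin at most $3w(\gamma)\le3\sigma_{j(\gamma)}$. The region of the cage of $\gamma$ lies in the ball of $\gamma$.*

*Proof.* Only constraints owned by $\gamma$ or its descendants contribute to the margin. Each contributes, in total, at most the weight of its owner, because it contributes only while its damage is at most $1$. Each cycle owns at most two constraints. The descendants $k$ generations below $\gamma$ have total weight at most $3^{-k}w(\gamma)$. So the margin is at most $2\sum_{k\ge0}3^{-k}w(\gamma)=3w(\gamma)$.

Let $j=j(\gamma)$, and let $p$ be the birth position of $\gamma$. The core $aS_j$ of the cage contains $p$, so it lies in $pB[2\sigma_j]$. Now apply (2). ∎

A free step ends in every region that it does not kill, and a paid step in round $r$ ends in $Q_{r-1}$. So Lemma 6.1 gives:

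**(∗)** *If a cycle of depth $l$ is exited in a round $r>l$, then its cage was released or killed at or before that step.*

**Lemma 6.2.** *If the owner of a route is exited and the route has not been killed, then the route that replaces it has strictly smaller rank.*

*Proof.* Use the notation of (4) for the old route, so that $p=gaut$. The element $g$ is a product of elements $h$, at most one for each earlier child of $\gamma_n$. By Lemma 6.1,
$$|g|\le\sum_{m\ge1}3\cdot4^{-m}\sigma_{j+1}=\sigma_{j+1}.$$
We have $p\in O(q,\varepsilon_{j^-})$, and $3\sigma_j$ is $\varepsilon_{j^-}$-small at $q$. Therefore
$$|q^{-1}a|\le|q^{-1}g^{-1}q|+|q^{-1}p|+|ut|<3\varepsilon_{j^-}.$$
So $a\in qV_{j^-}$, and hence $\beta=\alpha(a)>0$.

At the exit, the new position is written as $x'=hga'ut'$, where $|h|\le3\sigma_{j^+}$, $a'\in A_\beta$ and $t'\in S_{j^+}$. The new rank is $\alpha(a')\le\beta$.

Suppose that $\alpha(a')=\beta$. Then $\rho(a,a')\le\varepsilon_j/10$. By (1), the point $y=ga'ut$ satisfies
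$$\rho(y,p)\le\varepsilon_j/10+2\sigma_{j+1}<\varepsilon_j/3 .$$
Since $3\sigma_{j^+}$ is $\varepsilon_j$-small at $p$, (2) gives $x'=h\,y\,(t^{-1}t')\in O(p,\varepsilon_j)$. But this is the ball that was exited, a contradiction. ∎

**Lemma 6.3.** *At all times, $\operatorname{pay}(\gamma)\le3b(\gamma)$.*

*Proof.* Fix a moment, and use downward induction on the depth $n\ge1$ of $\gamma$. If $n$ exceeds the current round number, then $\operatorname{pay}(\gamma)=0$.

Put $b=b(\gamma)$. At most one step of round $n$ contributes to $\operatorname{pay}(\gamma)$, because such a step ends $\gamma$. It contributes at most $b$. Every other contribution is also a contribution to a child of $\gamma$.

Consider the last child born so far while the cage of $\gamma$ was present. At its birth $\operatorname{pay}(\gamma)<b$, by the release rule. By induction, this child accounts for at most $3b/8$ more. All later children together account for at most $\sum_m3\cdot2^{-m}b/8\le3b/8$. The total is at most $b+b+3b/4<3b$. ∎

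**Lemma 6.4.** *Every paid round terminates. A play with $c(0,n)<\infty$ for all $n$ has only finitely many cycles of each depth.*

*Proof.* Consider either such a play, or a history followed by a paid round $r$ that does not terminate. Suppose that there are infinitely many cycles of some depth. In the second situation this certainly happens at depth $r$. Let $n+1$ be the least such depth, so that $n+1\le r$ in the second situation. Then some cycle $\gamma$ of depth $n$ never ends and has infinitely many children, each of which is exited.

In both situations, the total amount paid at levels $\le n+1$ is finite. Also, only finitely many constraints in slots $\le n+1$ are killed. In the second situation this is because there are only finitely many free steps. In the first, each such constraint that is created after round $n$ and is later killed contributes at least $1$ to $c(0,n+1)$.

*Case 1: $n\ge1$ and the cage of $\gamma$ is eventually removed.* All later children of $\gamma$ own routes in slot $n$. From some time on, none of these routes is killed. Lemma 6.2 then gives an infinite decreasing sequence of ordinals, which is impossible.

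*Case 2: $n=0$, or the cage of $\gamma$ is never removed.* All children of $\gamma$ have the same budget $b'>0$. We claim that all but finitely many of them end with $\operatorname{pay}\ge b'$.

If we are in the second situation and $n+1=r$, this holds because all but finitely many steps pay the full budget of the current $\gamma_r$. Otherwise, all but finitely many of the children are exited in rounds numbered above $n+1$. By (∗), their cages are killed or released. Only finitely many are killed, and release requires $\operatorname{pay}\ge b'$. This proves the claim.

The claim makes the total amount paid at levels $\le n+1$ infinite, a contradiction. ∎

**Proposition 6.5.** *The construction is a ledger on $G$.*

*Proof.* Free rounds give **(M1)**.

For **(M2)**, use a paid round with the given bill. Before each step, choose a clopen neighbourhood $C'\subset C$ of the current position that misses every $E_m$ not containing that position. Then choose $x'\in C'\setminus F$ satisfying (5). Once a position is outside $E_m$, all later positions of the round are outside $E_m$, as required.

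For **(L1)**, Lemma 6.4 shows that for every $n$ the positions eventually stay in one $\rho$-ball of radius at most $8^{-n}$. They converge because $\rho$ is complete.

*Preparation for (L2) and (L3).* Let $\mathcal P$ converge to $x$. Then $\mathcal P$ has only finitely many cycles of each depth. This follows by induction on the depth: the children of a cycle that never ends have balls of one fixed radius, centred at their birth positions, and a convergent sequence exits only finitely many of these.

Given $k\geq 1$, let $M$ bound the child numbers of the final cycles of $\mathcal P$ at depths $1,\dots,k$. Let $N\ge k$ be so large that these cycles are current at the end of round $N$. Consider any play that shares its first $N$ rounds with $\mathcal P$, and call a cycle *new* if it is born after round $N$. After a restart at depth $l$ in a later round, all current cycles of depth $\ge l$ are new. This gives:

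**(∗∗)** *As long as no new cycle of depth $\le k$ has been exited, the restarts at depths $\le k$ after round $N$ occur at strictly decreasing depths. So there are at most $k$ of them. At each depth $\le k$, at most $k+1$ cycles have been current since the end of round $N$, and their child numbers are at most $M+k$.*

*Proof of* **(L2)**. Increasing $n$ only strengthens the conclusion, so assume $3(n+2)8^{-n}<\eta/2$. Put $k=n+1$.

For each $j$, the least $j'>j$ such that $3\sigma_{j'}$ is $\varepsilon_j$-small at $p$ is bounded as $p$ ranges over some neighbourhood of $x$. By induction on the depth, there are a neighbourhood $U_0$ of $x$ and an integer $J$, both independent of $N$, with the following property. If all positions after round $N$ lie in $U_0$, then all cycles of depth $\le k$ that are current from the end of round $N$ onward have index at most $J$.

Let $U\subset U_0$ be a neighbourhood of $x$ of $\rho$-diameter at most $\theta<\min\{\varepsilon_J,2^{-n}\}$. Take $N$ so large that the position at the end of round $N$ lies in $U$, and suppose that all later positions lie in $U$. Then no new cycle of depth $\le k$ is exited, so (∗∗) holds throughout. All cycles counted there have weight at least
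$$w_0=4^{-k(M+k)}\sigma_J .$$

We now estimate $c(N,n)$. Every amount paid at a level $\le n$ after round $N$ is added to the counter of the current cycle of depth $n$. By Lemma 6.3 and (∗∗), paid rounds contribute at most $3(n+2)8^{-n}$.

In free rounds, the extra charge $1$ never occurs in the first $n$ coordinates, because $\theta<2^{-n}$. By (∗∗), at most $2k(k+1)$ constraints occupy the slots $\le n$ after round $N$. Consider one of them, with core $Z$. Let $R_0$ be its margin at the end of round $N$ or at its creation, whichever is later. At that time $B[R_0]Z$ meets $U$, so
$$d(x',Z)\le R_0+\theta\qquad\text{for all }x'\in U.$$
Each term $\max\{0,d(x',Z)-R\}$ is added to the margin, unless the constraint is killed at that step. So these terms add up to at most $\theta$. The damage to this constraint after round $N$ is therefore at most $\theta/w_0+2^{-N}$. Altogether,
$$c(N,n)\le3(n+2)8^{-n}+2k(k+1)\big(\theta/w_0+2^{-N}\big).$$
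For small $\theta$, this is less than $\eta$ for all large $N$.

*Proof of* **(L3)**. Choose $n\geq 1$ with $O(x,(2n+2)2^{-n})\subset U$. Put $k=n$ and $\eta=16^{-n(M+n)}$. Suppose that $c(N,n)<\eta$.

We claim that no new cycle of depth $\le n$ is exited. Otherwise, let $\gamma$ be the first one. An $m$th child has at least $16^{-m}$ times the budget of its parent, so (∗∗) gives $b(\gamma)\ge\eta$. By (∗), the cage of $\gamma$ was killed or released. If it was killed, then $c(N,n)\ge1$. If it was released, then $c(N,n)\ge b(\gamma)\ge\eta$. Both are impossible, which proves the claim.

By (∗∗), from the end of round $N$ onward the position passes through at most $n+1$ balls of depth $n$, each of diameter at most $2\cdot8^{-n}$. Every later step has length at most $2^{-n}$. For a free step this follows from $c(N,n)<1$. For a paid step in round $r>N\geq n$, (5) bounds the length by $3\cdot8^{-r}$. Hence all later positions are within
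$$2(n+1)8^{-n}+n2^{-n}\le(2n+1)2^{-n}$$
of the position at the end of round $N$. For large $N$, that position lies in $O(x,2^{-n})$. So all later positions lie in $U$. ∎

## 7. Proof of Theorem A

If $G$ is not rich, apply Proposition 3.2.

By Proposition 6.5 and Theorem 4.2, all rich AZD Polish groups are homeomorphic to one another. It remains to identify one of them. The group
$$\Gamma=\{x\in\ell^2: nx_n\in\mathbb Z\text{ for all }n\ge1\}$$
is a nondiscrete, weakly closed, line-free subgroup of $\ell^2$. By [9], it is homeomorphic to $\mathfrak E_c$. So $\Gamma^\omega$ is an AZD Polish group homeomorphic to $\mathfrak E_c^\omega$. Every neighbourhood of its identity contains a coordinate copy of $\Gamma$, which is a subgroup that is not zero-dimensional. By (3), $\Gamma^\omega$ is rich. Hence every rich AZD Polish group is homeomorphic to $\mathfrak E_c^\omega$. ∎
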